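\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}
\title{On the closed sets invariant under two analytic circle maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend Furstenberg's $\times2,\times3$ theorem to all pairs of
real-analytic expanding maps of the circle, and to all pairs consisting
of $\times a$ and a non-constant real-analytic map.
\end{abstract}

\section{Introduction}

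Let $\T=\R/\Z$ and $T_a x=ax\bmod1$. A smooth map $g:\T\to\T$ is
\textbf{expanding} if $|(g^n)'|>1$ for some $n$. It is then topologically
conjugate to $T_a$, where $a$ is its degree \cite{Shub}. A set
$X\subseteq\T$ is \textbf{invariant} under $g$ if $g(X)\subseteq X$, and
\textbf{non-trivial} if it is closed, infinite and different from $\T$.
Furstenberg proved that $T_a$ and $T_b$, with $a,b\geq2$, have no common
non-trivial invariant set when $\log b/\log a$ is irrational
\cite{Furstenberg}.

We are concerned with the same question for non-linear maps. Call an
expanding map $g$ and a map $f$ \textbf{commensurable} if there is a
homeomorphism $H$ of $\T$ such that
\[
HgH^{-1}(x)=ax,\qquad HfH^{-1}(x)=bx+t,
\]
where $b\neq0$, and $t$ and $\log|b|/\log|a|$ are rational.

\begin{thm}\label{thm:main}
Let $f,g:\T\to\T$ be real-analytic, with $g$ expanding and $f$ not
constant. Assume that $f$ has no critical points, or that $g=T_a$. Then
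$f$ and $g$ have a common non-trivial invariant set if and only if they
are commensurable.
\end{thm}

The first alternative covers every pair of analytic expanding maps. The
second settles the problem, proposed by Hochman \cite{Hochman2018}, of
replacing $T_b$ in Furstenberg's theorem by a non-affine analytic map:

\begin{cor}
Let $a\geq2$ and let $f:\T\to\T$ be real-analytic and not affine. Then
every closed set invariant under $T_a$ and $f$ is finite or equal to $\T$.
In particular, every irrational point has a dense orbit under the
semigroup generated by $T_a$ and $f$.
\end{cor}

\begin{proof}
Homeomorphisms commuting with $T_a$ are affine, so $T_a$ and $f$ are not
commensurable. The orbit closure of an irrational point is infinite and
invariant.
\end{proof}

Analyticity cannot be weakened to $C^\infty$, since one can take a
$T_a$-invariant Cantor set and obtain $f$ by perturbing $T_a$ inside one
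of its gaps.

Nothing is assumed about the invariant set $X$. It may have dimension
zero, or be countable, and $g$ need not act transitively on it. Earlier
results require more of either the maps or the set. Commuting expanding
maps can be linearized together \cite{JohnsonRudolph}, which leads back to
Furstenberg's theorem. For self-similar and self-conformal sets, see
\cite{EKM,HochmanShmerkin}. The closest work is \cite{Hochman2018}, where
$g=T_a$, and the derivative of a smooth self-map of $X$ is shown to be a
rational power of $a$ at many points, under hypotheses such as
transitivity or positive entropy.

One step of our proof has a parallel in \cite{Hochman2023}. There, the analytic maps of a
Cantor set onto itself are counted by recording their action on a
distinguished sequence of gaps. The geometry of the set leaves few
possibilities for this action, and the action determines the map. Our maps
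are only into, and do not preserve gaps, so we record their action on a
distinguished finite cluster of points instead. This shows that the
self-maps of $X$ have subexponentially many jets at a suitable point. We
then show that words in $f$ and $g$ have exponentially many.

\section{Proof}

We first dispose of affine maps. The two estimates on jets come next, and
they prove the theorem when $f$ has no critical points. Critical points
are treated last. We identify subsets of $\T$ with periodic subsets of
$\R$, and circle maps with their lifts when no confusion can result.

\subsubsection*{Reduction to non-affine maps}

\begin{lem}\label{lem:affine}
The theorem holds when $g=T_a$ and $f(x)=bx+t$ with $b\neq0$.
\end{lem}

\begin{proof}
Suppose that $t\in q^{-1}\Z$ and that $|a|,|b|$ are powers of an integer
$c\geq2$. Then $\{x:qx\in\{0,\pm c^{-1},\pm c^{-2},\ldots\}\bmod 1\}$ is
non-trivial and invariant.

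Conversely, let $X$ be non-trivial and invariant. It has empty interior,
because $T_a$ is expanding. If $t\in q^{-1}\Z$, then $qX$ is non-trivial
and invariant under $T_{a^2}$ and $T_{b^2}$, so $\log|b|/\log|a|$ is
rational by Furstenberg's theorem.

Suppose that $t$ is irrational, and let $\varepsilon>0$ be small. Consider
the words $U_1\circ\cdots\circ U_n$ in which each $U_i$ is either
$T_a^{j_i+k_i}f$ or $T_a^{j_i}fT_a^{k_i}$. Switching $U_i$ changes the
word by the constant $\pm\delta_i$, where
$\delta_i=s_ia^{j_i}(a^{k_i}-1)t$ and $s_i$ is the slope of
$U_1\circ\cdots\circ U_{i-1}$. The $T_a$-orbit of $s_it$ is infinite, so
we can choose $j_i,k_i$ inductively with
$0<\operatorname{dist}(\delta_i,\Z)<\varepsilon$. By increasing $j_i$ we
also make this distance at least $\varepsilon/|a|$. If
$n>|a|/\varepsilon$, the images of a point of $X$ under these words are
$\varepsilon$-dense. Hence $X=\T$, a contradiction.
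\end{proof}

From now on $X$ is non-trivial and invariant under $f$ and $g$, and $H$ is
an orientation-preserving conjugacy from $g$ to $T_a$. By the lemma, it is
enough to reach a contradiction from the assumption that $HfH^{-1}$ is not
affine.

After replacing $g$ by an iterate and rotating, we may assume that
$a\geq2$ and that $g$ has a lift $G$ with $G(0)=0$ and
$\min G'>\lambda>1$. We lift $H$ so that $HG=aH$. If $H$ is an analytic
diffeomorphism we use it as a coordinate. This leaves two cases:
\begin{itemize}
\item The \textbf{linear case}: $g=T_a$, and $f$ is not affine.
\item The \textbf{non-linear case}: $H$ is not an analytic diffeomorphism,
$f$ has no critical points, and $HfH^{-1}$ is not affine.
\end{itemize}

\subsubsection*{Gaps and clusters}

Let $N(A,r)$ be the least number of intervals of length $r$ needed to
cover $A$. We say that $A$ is \textbf{$C$-porous} if every interval $I$ of
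length at most $1$ has a subinterval of length $|I|/C$ disjoint from $A$.

A \textbf{$(k,K,r)$-cluster at $x$} is a set of $k+1$ points of $X$ that
lie within $r$ of $x$ and are at distance at least $r^K$ from each other.
A set $Y\subseteq X$ \textbf{carries clusters} if for every $k\geq1$ there
is a $K$ such that, for arbitrarily small $r$, there is a
$(k,K,r)$-cluster at some point of $Y$.

\begin{lem}\label{lem:cover}
There is a $C$ such that $X$ is $C$-porous and
\begin{equation}\label{eq:local}
N(X\cap I,\rho|I|)\leq C\,N(X,\rho)\qquad\text{whenever }|I|\leq1,\ \rho\leq1.
\end{equation}
Every infinite closed $g$-invariant set $Y\subseteq X$ carries clusters.
\end{lem}

\begin{proof}
Let $n$ be minimal with $|G^nI|\geq1$. Then $G^n$ has bounded distortion
on $I$, the length of $G^nI$ is bounded, and $G^n(X\cap I)\subseteq X$.
Pulling back a gap of $X$ gives porosity, and pulling back a cover of $X$
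gives \eqref{eq:local}.

The last assertion is a variant of the Morse--Hedlund argument
\cite{MorseHedlund}. Take distinct points of $Y$ at distance less than $r$
and iterate them. Their distance grows at each step by a factor between
$\lambda$ and $\max G'$. So at least $c\log(1/r)$ distances occur in $Y$
that differ from each other by more than $2r$, and
$N(Y,r)^2\geq c\log(1/r)$. If for all small $r$ there is no
$(k,K,r)$-cluster at a point of $Y$, then $N(Y,r^K)\leq2kN(Y,r)$ for all
small $r$. Fixing such an $r$, we get $N(Y,r^{K^j})=O((2k)^j)$. This
contradicts the lower bound when $K>4k^2$.
\end{proof}

By \eqref{eq:local} and submultiplicativity, there is a $\gamma\geq0$, the
box dimension of $X$, such that
\[
N(X,\rho)=\rho^{-\gamma+o(1)}\qquad\text{as }\rho\to0.
\]
The gaps of $X$ will be used through the following result.

\begin{thm}[Hochman \cite{Hochman2014}]\label{thm:inverse}
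For every $C>1$ and $\varepsilon>0$ there is an $\eta>0$ such that the
following holds for all small $\rho$. If $A,A'\subseteq[-1,1]$ are
non-empty, $A$ is $C$-porous and $N(A',\rho)\geq\rho^{-\varepsilon}$, then
$N(A+A',\rho)\geq\rho^{-\eta}N(A,\rho)$.
\end{thm}

This is the inverse theorem for entropy \cite[Theorem 2.7]{Hochman2014},
applied to the uniform measures on maximal $\rho$-separated subsets of $A$
and $A'$. By porosity, no component of the first measure is nearly
uniform. If convolution did not increase entropy, the second measure would
therefore be nearly atomic at almost all scales, and would have small
entropy.

\subsubsection*{The action of self-maps on a cluster}

Let $\cW(n,k,D)$ be the set of smooth maps $w:\T\to\T$ with
$w(X)\subseteq X$ whose derivatives of orders $1,\ldots,k+1$ are bounded
by $e^{Dn}$. The \textbf{$k$-jet} of $w$ at $x$ is
$(w(x),w'(x),\ldots,w^{(k)}(x))\in\T\times\R^k$. A subfamily of
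$\cW(n,k,D)$ has \textbf{few jets at $x$} if its $k$-jets at $x$ can be
covered by at most $(3/2)^n$ sets of diameter $e^{-Dn}$.

\begin{prop}\label{prop:few}
Fix $k,D\geq1$.
\begin{enumerate}
\item If $\gamma=0$ and $Y$ carries clusters, then for arbitrarily large
$n$ the family $\cW(n,k,D)$ has few jets at some point of $Y$.
\item If $\gamma>0$, then for arbitrarily large $n$ the family of
$w\in\cW(n,k,D)$ satisfying
\begin{equation}\label{eq:distortion}
|w'|\geq1\quad\text{and}\quad|w''|\leq D|w'|^2\quad\text{on }\T
\end{equation}
has few jets at some point of $X$.
\end{enumerate}
\end{prop}

The second part combines linearization with Theorem \ref{thm:inverse}, as
was done for affine maps in \cite{Hochman2017} and for analytic iterated
function systems in \cite{Rapaport}.

\begin{proof}
Let $x_0,\ldots,x_k$ be a $(k,K,r)$-cluster at $x$ with $r$ small, and put
$n=\lfloor\log(1/r)/(3D)\rfloor$. We first check that the action on the
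cluster determines the jet. Let $w,\tilde w\in\cW(n,k,D)$ agree up to
$r^{Kk+1}$ at each $x_i$. Since $re^{Dn}$ is small, the same is true of
suitable lifts. Let $P$ be the polynomial of degree at most $k$ that
interpolates $w-\tilde w$ at the $x_i$. By Lagrange's formula, $P$ and its
derivatives at $x$ are $O(r)$. By Rolle's theorem, the derivatives of
$w-\tilde w-P$ at $x$ of orders $0,\ldots,k$ are $O(re^{Dn})$. So the
$k$-jets of $w$ and $\tilde w$ at $x$ are within $e^{-Dn}$.

It therefore suffices to count the possibilities for
$(w(x_0),\ldots,w(x_k))$ at resolution $r^{Kk+1}$. If $\gamma=0$ there are
at most $N(X,r^{Kk+1})^{k+1}=e^{o(n)}$ of them, which proves the first
part.

Let $\gamma>0$. Fix a large integer $E$ and put $r=\rho^E$, $K=2$ and
$L=E(2k+1)$, so that the resolution is $\rho^L$. Take $\eta$ from Theorem
\ref{thm:inverse} with $\varepsilon=1/L$, and let $\rho\to0$. Call
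$y\in X$ \textbf{rich} if
\[
N(X\cap[y-\rho^i,y+\rho^i],\rho^{i+1})\geq\rho^{-\gamma+\eta/2}
\qquad\text{for }1\leq i\leq2L.
\]
Put $R=2L+1$. Cover $X$ by $N(X,\rho^i)$ intervals of length $\rho^i$. If
one of them contains a point that fails the condition at $i$, its
intersection with $X$ is covered by fewer than $\rho^{-\gamma+\eta/2}$
intervals of length $\rho^{i+1}$. By \eqref{eq:local}, the points that are
not rich are thus covered by $\rho^{-\gamma R+\eta/2+o(1)}$ intervals of
length $\rho^R$. So the set $X_*$ of rich points has
$N(X_*,\rho^R)=\rho^{-\gamma R+o(1)}$, and \eqref{eq:local} gives
$N(X_*,r^2)\geq r^{-2\gamma+o(1)}$. Since $N(X,r)=r^{-\gamma+o(1)}$, there
is a $(k,2,r)$-cluster of rich points at some $x\in X$.

We claim that for a rich point $y$, the values $w(y)$ are covered by
$\rho^{-6}$ intervals of length $\rho^L$. This will finish the proof,
because $\rho^{-6(k+1)}\leq(3/2)^n$ if $E$ is large enough.

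We have $1\leq|w'(y)|\leq\rho^{-L}$. Divide the maps into at most
$\rho^{-2}$ classes, in each of which $w'(y)$ equals some $s$, with
$1\leq|s|\leq\rho^{-L}$, up to a factor $1+\rho$. Fix a class, let $V$ be
its set of values at $y$, and put $t_i=|s|\rho^i$. Let $i_0\leq L+1$ be
the first index with $t_{i_0}\leq\rho$. Then $t_{i_0}>\rho^2$, so
$N(V,t_{i_0})\leq2\rho^{-2}$.

Let $i_0\leq i<i_0+L$. By \eqref{eq:distortion} the function $1/w'$ is
$D$-Lipschitz, so $|w''|=O(s^2)$ within $\rho^i$ of $y$. Hence for
$|u|\leq\rho^i$,
\[
w(y+u)=w(y)+su+O(\rho t_i+t_i^2)=w(y)+su+O(t_{i+1}).
\]
Consequently, for every interval $J$ of length $t_i$, the set
\[
s\cdot\big((X-y)\cap[-\rho^i,\rho^i]\big)+(V\cap J)
\]
has diameter $O(t_i)$ and lies within $O(t_{i+1})$ of $X$. By
\eqref{eq:local} it is covered by $\rho^{-\gamma+o(1)}$ intervals of
length $t_{i+1}$. Rescale by $1/t_i$. The first summand is then $C$-porous
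and, since $y$ is rich, its covering number at scale $\rho$ is at least
$\rho^{-\gamma+\eta/2}$. Theorem \ref{thm:inverse} forces
$N(V\cap J,t_{i+1})<\rho^{-1/L}$. Multiplying over $i$ gives
$N(V,\rho^L)\leq2\rho^{-3}$, and summing over the classes proves the
claim.
\end{proof}

\subsubsection*{The action on projective structures}

To tell words apart we use the Schwarzian derivative $S$. For a local
diffeomorphism $h$ and a function $Q$, put
\[
h_*Q=\frac{Q-Sh}{(h')^2}\circ h^{-1}.
\]
If $Q=S\Psi$ then $h_*Q=S(\Psi\circ h^{-1})$. Thus
$(h_1h_2)_*=(h_1)_*(h_2)_*$.

Choose $r_0>0$ so that $G^{-1}$ extends holomorphically to the strip
$|\operatorname{Im}z|<2r_0$, with $0<|(G^{-1})'|\leq\lambda^{-1}$ and with
bounded Schwarzian. Let $\Z_a=\varprojlim\Z/a^n\Z$, and for $\xi\in\Z_a$
let $\xi_n\in[0,a^n)$ be its residue modulo $a^n$. Normalize the inverse
branches $G^{-n}(x+\xi_n)$ by affine maps so that they have value $0$ and
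derivative $1$ at $0$. By the chain rule and the contraction of $G^{-1}$,
they converge to an analytic function $\Psi_\xi$ on $\R$ with
$\Psi_\xi'>0$, depending continuously on $\xi$. Put $Q_\xi=S\Psi_\xi$. On
the strip,
\begin{equation}\label{eq:Qapprox}
Q_\xi(z)=(SG^{-n})(z+\xi_n)+O(\lambda^{-2n}),
\end{equation}
and since $G(x+1)=G(x)+a$,
\begin{equation}\label{eq:Qrules}
Q_\xi(x+1)=Q_{\xi+1}(x),\qquad G_*Q_\xi=Q_{a\xi}.
\end{equation}
In the linear case every $Q_\xi$ is zero.

A \textbf{state} is a pair $\sigma=(z,Q)$, where $z\in\T$ and $Q$ is the
germ of a real-analytic function at $z$. States converge if the points and
all derivatives at these points converge. A map $h$ with $h'(z)\neq0$ acts
by $h_*\sigma=(h(z),h_*Q)$. This action is continuous, and is injective on
the states at a given point.

Let $\cK_\varepsilon$ be the set of states $(z,Q)$ such that $Q$ is
holomorphic on the disc of radius $r_0$ about $z$, and
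$|Q-Q_\xi|\leq\varepsilon$ there for some $\xi$. These sets are compact,
and they decrease to $\cK_0$ as $\varepsilon\to0$.

Fix $\kappa>0$, and call a point, or a state at that point, \textbf{safe}
if its distance from every critical point of $f$ is at least $\kappa$.
Write
\[
W_m=g^m\circ f.
\]
By \eqref{eq:Qapprox} there are $m_0$ and $C_0$ such that for $m\geq m_0$,
\begin{equation}\label{eq:contract}
\sigma\in\cK_1\text{ is safe}\quad\Longrightarrow\quad
(W_m)_*\sigma\in\cK_{C_0\lambda^{-2m}}.
\end{equation}
We take $m_0$ so large that, for $m\geq m_0$, also $|W_m'|\geq2$ within
$\kappa/2$ of every safe point.

The next lemma is analogous to dichotomies of Ren and Shen \cite{RenShen}
and of Gao and Shen \cite{GaoShen}, which likewise spread a coincidence
between two backward branches by analytic continuation.

\begin{lem}\label{lem:rigid}
In the non-linear case, $g_*$ is injective on $\cK_0$, and
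$(W_m)_*\cK_0$ is disjoint from $\cK_0$ for every $m\geq0$.
\end{lem}

\begin{proof}
Let $\cA$ be the set of analytic diffeomorphisms $h$ of $\R$ such that
$h_*Q_\xi=Q_\zeta$ for some $\xi,\zeta$. Equivalently,
$\Psi_\zeta h\Psi_\xi^{-1}$ is a M\"obius map. Suppose that elements of
$\cA$ converge locally uniformly to a homeomorphism. Along any subsequence
on which $\xi$ and $\zeta$ converge, the M\"obius maps converge as well.
So the limit belongs to $\cA$, and the convergence is locally $C^\infty$.

Put $R_s(x)=H^{-1}(H(x)+s)$. We claim that
\begin{equation}\label{eq:notdense}
\{s:R_s\in\cA\}\text{ is not dense in }\R.
\end{equation}
Otherwise every $R_s$ belongs to $\cA$, and $s\mapsto R_s$ is continuous
in the $C^1$ topology. Since $H$ commutes with integer translations,
$\int_0^1R_s(x)\,ds=H(x)+\text{const}$. So $H$ is a $C^1$ diffeomorphism.
From $G^{-n}=H^{-1}(a^{-n}H)$ we then get $\Psi_0=H/H'(0)$, and $H$ is an
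analytic diffeomorphism, contrary to assumption.

Suppose that $Q_\xi=Q_{\xi+\zeta}$ near some point, with $\zeta\neq0$. By
analyticity this holds on $\R$. By \eqref{eq:Qrules} and the density of
$\Z$ in $\Z_a$, it holds for every $\xi$. Hence $Q_0=Q_{j\zeta}$ for all
$j\in\Z$. By \eqref{eq:Qrules}, the map
$R_{j\zeta_n/a^n}=G^{-n}(G^n+j\zeta_n)$ takes $Q_0$ to
$Q_{j(\zeta-\zeta_n)/a^n}$, and so belongs to $\cA$. Since $\Z_a$ is
torsion-free, the orders of the points $\zeta_n/a^n$ in $\T$ are
unbounded. This contradicts \eqref{eq:notdense}. Thus any germ of $Q_\xi$
determines $\xi$.

Now if $g_*(x,Q_\xi)=g_*(x',Q_{\xi'})$, then $Gx'=Gx+j$ for an integer
$j$, and $a\xi'+j=a\xi$. So $a$ divides $j$, the points $x,x'$ agree
modulo $1$, and the two states are equal. This is the first assertion.

Suppose that the second assertion fails. Then a lift $F$ of some $W_m$
satisfies $F_*Q_{\xi^0}=Q_{\zeta^0}$ near a point, and hence on $\R$. Let
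$b\neq0$ be the degree of $W_m$. Translating by integers and using density
again, we find $c\in\Z_a$ with $F_*Q_\xi=Q_{b\xi+c}$ for all $\xi$. Write
$HFH^{-1}(u)=bu+p(u)$, where $p$ has period $1$ and, by assumption, is not
constant. The maps $F_n=G^{-n}(FG^n+c_n)$ satisfy
\[
(F_n)_*Q_\xi=Q_{b\xi+(c-c_n)/a^n},\qquad
HF_nH^{-1}(u)=bu+a^{-n}\big(p(a^nu)+c_n\big).
\]
Pass to a subsequence on which $c_n/a^n\to t$ in $\R$ and
$(c-c_n)/a^n\to c'$ in $\Z_a$. Then $F_n\to F_\infty=H^{-1}(bH+t)$, and
$(F_\infty)_*Q_\xi=Q_{b\xi+c'}$ for all $\xi$. The subgroup $b\Z_a$ is
open, so for large $n$ we can write $(c-c_n)/a^n-c'=b\theta_n$ with
$\theta_n\in\Z_a$. Then $E_n=F_\infty^{-1}F_n$ takes every $Q_\xi$ to
$Q_{\xi+\theta_n}$, so all powers of $E_n$ belong to $\cA$.

The increasing map $HE_nH^{-1}$ commutes with translation by $a^{-n}$. Its
translation number $\tau_n$ tends to $0$, and for all $j\in\Z$,
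\[
|HE_n^jH^{-1}(u)-u-j\tau_n|\leq a^{-n}.
\]
If $\tau_n\neq0$ infinitely often, then every $R_s$ is a limit of powers
of the $E_n$, which contradicts \eqref{eq:notdense}. So some $E_n$ fixes
three points $x,x+1,x+2$. These points determine the M\"obius maps
$\Psi_{j\theta_n}E_n^j\Psi_0^{-1}$. Hence, as $j\to\infty$, a subsequence
of the iterates $E_n^j$ converges on $[x,x+2]$ to a homeomorphism. This
forces $E_n$ to be the identity. Then $F_n=F_\infty$ and $p$ is constant,
a contradiction.
\end{proof}

\subsubsection*{Recovering a word from its jet}

\begin{lem}\label{lem:decode}
There is an integer $B$ with the following property. For every $\ell$, and
every $M$ that is large enough in terms of $\ell$, each state is equal to
$(W_m)_*\sigma$ for at most $B$ pairs $(m,\sigma)$ such that
$M\leq m\leq M+\ell$ and $\sigma\in\cK_{C_0\lambda^{-2M}}$ is safe.
\end{lem}

\begin{proof}
Consider first the non-linear case. Distinct states with the same image
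under $g_*$ lie at distinct preimages of a point, and these are uniformly
separated. So by Lemma \ref{lem:rigid} and compactness, $g_*$ is injective
on $\cK_{\varepsilon_0}$ for some $\varepsilon_0>0$. Fix $j\geq m_0$ with
$C_0\lambda^{-2j}\leq\varepsilon_0$. By the same lemma and compactness,
$(W_j)_*\cK_{\varepsilon_1}$ is disjoint from $\cK_{\varepsilon_1}$ for
some $0<\varepsilon_1\leq1$.

Let $(W_m)_*\sigma=(W_{m'})_*\sigma'$, where $j\leq m\leq m'$ and
$\sigma,\sigma'\in\cK_{\varepsilon_1}$. By \eqref{eq:contract} we can
cancel $g_*$ repeatedly, and obtain
\[
(W_j)_*\sigma=(W_{j+m'-m})_*\sigma'.
\]
The left side is not in $\cK_{\varepsilon_1}$, so \eqref{eq:contract}
bounds $m'-m$. Taking $m=m'$, we see that for each $m$ there are at most
$|\deg W_j|$ possibilities for $\sigma$. This gives $B$.

Now consider the linear case. Let $\Gamma$ be the group of maps
$\tau(x)=\pm x+\beta$, $\beta\in\T$, for which $f\circ\tau-f$ is constant.
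It is finite, because $f'$ is not constant. Suppose that a real M\"obius
map $\tau$ satisfies $f\circ\tau=\alpha f+\text{const}$ on an interval,
with $\alpha>0$. Then $(f'\circ\tau)\tau'=\alpha f'$. The left side would
be unbounded near a real pole of $\tau$, so $\tau$ is affine. Comparing
the least periods of the two sides gives $\tau'=\pm1$, and comparing their
supremum norms gives $\alpha=1$. So $\tau\in\Gamma$.

Take $B=|\Gamma|$. Suppose that for some $\ell$ and arbitrarily large $M$
there are $B+1$ distinct pairs $(m_i,(z_i,Q^i))$ with the same image. Pass
to a subsequence on which each $m_i-M$ is constant and each $z_i$
converges. Define $\tau_{ij}$ near $z_i$ by
\[
\tau_{ij}(z_i)=z_j,\qquad
f\circ\tau_{ij}-f(z_j)=a^{m_i-m_j}\big(f-f(z_i)\big).
\]
Since the points are safe, these maps are defined and converge on discs of
fixed radius. We have $(\tau_{ij})_*Q^i=Q^j$, so on these discs
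\begin{equation}\label{eq:Stau}
S\tau_{ij}=O(\lambda^{-2M}).
\end{equation}
Here we may assume that $\lambda^2>a$, since $G'=a$. The limits of the
$\tau_{ij}$ are therefore M\"obius maps. By the previous paragraph, the
$m_i$ have a common value $m$, and the limits of the $z_i$ lie in one
$\Gamma$-orbit. So two of them, say $z_i$ and $z_j$, have the same limit.

The two pairs are distinct, so $z_i\neq z_j$. Hence $t=f(z_j)-f(z_i)$ is
non-zero and tends to $0$. Also $a^mt\in\Z$, so $|t|\geq a^{-M-\ell}$. The
map $\tau_{ij}=f^{-1}(f+t)$ is the time-$t$ map of the vector field
$v=1/f'$, and therefore $S\tau_{ij}=tv'''+O(t^2)$. Dividing
\eqref{eq:Stau} by $t$ shows that $v'''=0$ on an interval. So the periodic
function $1/f'$ is a polynomial, and $f$ is affine, a contradiction.
\end{proof}

\begin{prop}\label{prop:many}
Let $Y\subseteq X$ consist of safe points. Suppose that there is an $\ell$
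such that, for each $y\in Y$, any $\ell$ consecutive integers $m\geq m_0$
include one with $W_m(y)\in Y$. Then there are $k,D$ such that for all
large $n$, the family $\cW(n,k,D)$ does not have few jets at any point of
$Y$. If $f$ has no critical points, the same is true of the subfamily
satisfying \eqref{eq:distortion}.
\end{prop}

Separating compositions through their action on a space of analytic
functions is also the method of \cite{BKT}.

\begin{proof}
Apply Lemma \ref{lem:decode} with $2B\ell$ in place of $\ell$, and fix a
large $M$. Let $\cK$ be the compact set of safe states in
$\cK_{C_0\lambda^{-2M}}$. Below, $m$ ranges over $[M,M+2B\ell]$.

For each $x\in Y$ there are at least $(2B)^n$ sequences $(m_1,\ldots,m_n)$
along which the successive images of $x$ stay in $Y$. Write
$w=W_{m_n}\circ\cdots\circ W_{m_1}$. By \eqref{eq:contract}, the
successive images of $\sigma_0=(x,Q_0)$ stay in $\cK$.

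Let $d_j$ be the distance between states obtained by comparing their
points and their derivatives of orders $0,\ldots,j$. Given a set $\Sigma$
of states of small $d_j$-diameter, consider the pairs $(m,\sigma)$ with
$\sigma\in\cK$ and $(W_m)_*\sigma\in\Sigma$. Group them according to $m$
and the inverse branch of $W_m$ on which the point of $\sigma$ lies. Safe
points on different branches are uniformly separated.

There are $j$ and $\delta>0$ such that there are at most $B$ groups
whenever $\Sigma$ has $d_j$-diameter at most $\delta$. Otherwise, letting
$j\to\infty$ and $\delta\to0$, compactness would give a state with $B+1$
representations, contrary to Lemma \ref{lem:decode}. Inverse branches act
smoothly on jets of order $j$. So for some $C\geq1$, the $d_j$-diameter of
each group is at most $C$ times that of $\Sigma$. By induction, a set of
$d_j$-diameter $\delta C^{-n}$ contains $w_*\sigma_0$ for at most $B^n$
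sequences.

Put $k=j+3$. Each $w$ is a composition of $n$ maps from a finite set, so
its derivatives up to order $k+1$ are at most $e^{O(n)}$. The derivatives
of $w_*Q_0$ at $w(x)$ up to order $j$ are polynomials, with bounded
coefficients, in $1/w'(x)$ and $w''(x),\ldots,w^{(k)}(x)$. Also
$|w'(x)|\geq1$. Hence, for $D$ large, words whose $k$-jets at $x$ are
within $e^{-Dn}$ give states within $\delta C^{-n}$. So at least $2^n$
sets of diameter $e^{-Dn}$ are needed to cover the jets.

If $f$ has no critical points then $|W_m'|\geq2$ everywhere. By the chain
rule, $|w''|/|w'|^2$ is then bounded by a geometric series, which gives
\eqref{eq:distortion} for large $D$.
\end{proof}

When $f$ has no critical points we can take $Y=X$, which carries clusters
by Lemma \ref{lem:cover}. Propositions \ref{prop:few} and \ref{prop:many}
then contradict each other, and the theorem is proved for such $f$.

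\subsubsection*{Critical points, when the dimension is zero}

It remains to treat $g=T_a$ and an $f$ whose critical set $Z$ is
non-empty. Suppose first that $\gamma=0$. The difficulty is that an orbit
can stay near a periodic critical point for a long time. We show that this
would itself force $\gamma>0$.

Let $X'$ be the set of non-isolated points of $X$. It is non-empty, closed
and invariant, since $f$ and $g$ are finite-to-one. Replacing $a$ by a
power, we may assume that all periodic points of $g$ in $Z$ are fixed, and
that $X'$ contains a fixed point of $g$ if it contains a periodic one.
Choose $\kappa$ so small that an orbit segment staying within $\kappa$ of
$Z$ follows an orbit segment contained in $Z$. A long unsafe orbit segment
must then pass very close to a fixed point in $Z$.

\begin{lem}\label{lem:approach}
Let $Y\subseteq X$ be $g$-invariant and carry clusters, and suppose that
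$W_{m_0}(y)\in Y$ for every safe $y\in Y$. Then $\overline Y$ contains a
point of $Z$ that is fixed by $g$.
\end{lem}

\begin{proof}
Otherwise the unsafe orbit segments in $Y$ have bounded length. So the set
of safe points of $Y$ satisfies the hypothesis of Proposition
\ref{prop:many}. It also carries clusters, as we see by applying a bounded
power of $g$ to a cluster and increasing $K$ by one. This contradicts the
first part of Proposition \ref{prop:few}.
\end{proof}

Let $P$ be the finite set of fixed points of $g$ in $X'$. It is not empty.
Otherwise $X'$ would contain no periodic point, so it would be infinite
and carry clusters, contrary to Lemma \ref{lem:approach}. For $p\in P$ put
\[
U_p=\{u\in\R:p+a^ju\in X\text{ for all }j\in\Z\}.
\]
This set is closed and satisfies $aU_p=U_p$. Moreover,
\begin{equation}\label{eq:blowup}
p+u_i\in X,\quad n_i\to\infty,\quad a^{n_i}u_i\to u
\qquad\Longrightarrow\qquad u\in U_p.
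\end{equation}
In particular $U_p\neq\{0\}$, because $p$ is not isolated.

Let $Y_p\subseteq X'$ be the set of points $w(p)$, where
$w=W_{m_n}\circ\cdots\circ W_{m_1}$, $n\geq1$, all $m_i\geq m_0$, and
$W_{m_i}\circ\cdots\circ W_{m_1}(p)$ is safe for $1\leq i<n$. If
$0\neq u\in U_p$, the points $W_{m_0}(p+a^{-j}u)$, for $k+1$ consecutive
large values of $j$, form a cluster at $W_{m_0}(p)$ with $K=2$. So Lemma
\ref{lem:approach} applies to $Y_p$, and we can choose a
\textbf{successor} $p'\in\overline{Y_p}\cap P\cap Z$ of $p$.

Let $d$ be the order of vanishing of $f-f(p)$ at $p$. A word $w$ as above
is $f$ followed by a composition of uniformly expanding branches, and this
composition has bounded distortion. Hence there is a number $s(w)$,
bounded away from $0$, such that
\[
w(p+u)-w(p)=s(w)u^d(1+o(1))\qquad\text{as }s(w)u^d\to0,
\]
uniformly in $w$. Choose words $w_i$ with $w_i(p)\to p'$, and integers
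$n_i\to\infty$ such that $a^{n_i}(w_i(p)-p')$ tends to a limit $v$. If
$p'\notin Y_p$ we can arrange that $v\neq0$. Passing to a subsequence,
choose integers $j_i$ with $a^{n_i-dj_i}s(w_i)\to\beta\neq0$. Applying
\eqref{eq:blowup} at $p'$ to the points $w_i(p+a^{-j_i}u)$ gives
\begin{equation}\label{eq:poly}
u\in U_p\quad\Longrightarrow\quad v+\beta u^d\in U_{p'}.
\end{equation}

The successor map has a cycle, which lies in $Z$. Suppose that
$p'\notin Y_p$ at some step of the cycle. Compose the maps \eqref{eq:poly}
around the cycle, ending with that step, and insert a factor $a^{-j}$ with
$j$ large just before it. We obtain a non-constant polynomial $\pi$ with
$\pi(U_{p'})\subseteq U_{p'}$ and $\pi(0)\neq0$. Let $I$ be a short closed
interval about $\pi(0)\in U_{p'}$. For large $j$, the maps
$u\mapsto\pi(a^{-j}u)$ and $u\mapsto\pi(a^{-j-1}u)$ are contractions of
$I$ with non-vanishing derivatives and disjoint images. Their attractor
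has positive dimension and lies in $U_{p'}$. So $\gamma>0$, a
contradiction.

Otherwise $p'\in Y_p$ at every step, and some word $h$ in $f$ and $g$ has
a critical fixed point $p\in P$. Translation by $p$ commutes with $g$, so
we may take $p=0$. Lift $h$ so that $h(0)=0$. Since $h'$ is periodic, $h$
is not a monomial, and near $0$,
\[
h(u)=\beta u^de^{\psi(u)},\qquad\psi(u)=\alpha u^q(1+O(u)),
\]
for some $d\geq2$, $q\geq1$ and $\alpha,\beta\neq0$.

Fix a large constant $\Lambda$. Given $n$, choose $y_0\in U_0$ with
$a^{-1}\leq(a\Lambda)^{n+1}|y_0|\leq1$. Define
$y_{j+1}=a^{l_j}\beta y_j^d$ for $0\leq j<n$, choosing the integer $l_j$
so that $\Lambda\leq|y_{j+1}/y_j|<a\Lambda$. Then $|y_j|\leq1/\Lambda$ and
$l_j\geq d$. For $\epsilon\in\{0,1\}^n$ define points of $X$ by
\[
x_0=y_0,\qquad x_{j+1}=a^{l_j-d\epsilon_j}h(a^{\epsilon_j}x_j).
\]
Writing $x_j=y_je^{\theta_j}$, we have $\theta_0=0$ and
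\begin{equation}\label{eq:theta}
\theta_{j+1}=d\theta_j+\psi(a^{\epsilon_j}y_je^{\theta_j}).
\end{equation}
For $\Lambda$ large, induction gives
\[
|\theta_{j+1}|\leq4|\alpha|a^q|y_j|^q
\leq4|\alpha|a^q\Lambda^{-q}|y_{j+1}|^q.
\]
Let two sequences $\epsilon$ differ for the last time at $j$. By
\eqref{eq:theta} and this bound, their values of $\theta_{j+1}$ differ by
at least $\frac12|\alpha||y_j|^q$. The later steps do not decrease the
difference, because the right side of \eqref{eq:theta} has derivative at
least $1$ in $\theta_j$. So the $2^n$ points $x_n$ are $C^{-n}$-separated
for a constant $C$. Again $\gamma>0$, a contradiction.

\subsubsection*{Critical points, when the dimension is positive}

Finally, let $g=T_a$ and $\gamma>0$. This case belongs to the theory of
Host's theorem \cite{Host,HochmanShmerkin,Hochman2018}. We include a short
proof, whose last step is in the spirit of \cite{Hochman2022}.

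The entropy of $g|_X$ is $\gamma\log a$, so $X$ carries an ergodic measure
$\mu$ of positive entropy. Extend the base-$a$ digits of
$x=\sum_{i\geq1}\omega_ia^{-i}$ to a two-sided stationary process
$\omega$. Let $\mu_\omega$ be the law of $x$ given $(\omega_i)_{i\leq0}$.
It is almost surely non-atomic. Write $e(y)=e^{2\pi iy}$, and put
\[
\widehat\mu_\omega(s)=\int e(sy)\,d\mu_\omega(y),\qquad
\Phi(s)=\E|\widehat\mu_\omega(s)|.
\]
If $I$ ranges over the $a$-adic intervals of length $a^{-j}$, stationarity
gives
\begin{equation}\label{eq:Phi}
\E\sum_I\Big|\int_Ie(a^jsy)\,d\mu_\omega(y)\Big|=\Phi(s).
\end{equation}
So $\Phi(a^ns)$ decreases to a limit $\Phi_\infty(s)$.

We claim that $\Phi_\infty$ vanishes outside a countable set. Otherwise
its graph has a non-isolated point off the horizontal axis. That is, there
are $s_i\to s$ with $s_i\neq s$ and
$\Phi_\infty(s_i)\to\Phi_\infty(s)=c>0$. Passing to a subsequence, choose
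$n_i\to\infty$ with $a^{n_i}(s_i-s)\to\theta\neq0$. Fix $j$, let $y_I$ be
the left endpoint of $I$, and put $z_I=\int_Ie(a^{n_i}sy)\,d\mu_\omega(y)$.
As $i\to\infty$, we have by \eqref{eq:Phi}
\[
\E\sum|z_I|=c+o(1),\qquad\E\Big|\sum z_I\Big|\geq c,
\]
and also
\[
\E\Big|\sum z_Ie(\theta y_I)\Big|
\geq\Phi(a^{n_i}s_i)-O(a^{-j})-o(1)\geq c-O(a^{-j})-o(1).
\]
For unit complex numbers $u_I$,
\[
\Big(\sum|z_I|\Big)^2-\Big|\sum|z_I|u_I\Big|^2
=\frac12\sum_{I,J}|z_I||z_J||u_I-u_J|^2.
\]
Apply this to the phases of the two sums. The triangle inequality gives
\[
\E\sum_{I,J}|z_I||z_J||e(\theta y_I)-e(\theta y_J)|^2=O(a^{-j})+o(1).
\]
On the other hand, $\E\sum_{I,J}|z_I||z_J|\geq c^2$ and
$|z_I|\leq\mu_\omega(I)$. Since $\mu_\omega$ is non-atomic, there is a
$\delta>0$ such that, for all large $j$, the pairs with
$|e(\theta y_I)-e(\theta y_J)|<\delta$ contribute at most $c^2/2$ to this
expectation. So the left side of the last display is at least
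$\delta^2c^2/2$. For large $j$ this is a contradiction, and the claim
follows.

Fix an integer $q\neq0$ and $L\geq0$. Condition on $(\omega_i)_{i\leq n}$,
and linearize $f$ on the resulting interval of length $a^{-n}$. If
$\omega^{(n)}$ denotes $\omega$ shifted $n$ places, then as $n\to\infty$,
\[
\Big|\int e(qa^{n+L}f(x))\,d\mu(x)\Big|
\leq\E\big|\widehat\mu_{\omega^{(n)}}(qa^Lf'(x))\big|+o(1).
\]
The functions $\widehat\mu_\omega$ are equicontinuous. So by the ergodic
theorem, almost surely the averages of $|\widehat\mu_{\omega^{(n)}}(s)|$
tend to $\Phi(s)$ for all $s$ simultaneously. The averages of the right
side therefore tend to $\int\Phi(qa^Lf')\,d\mu$. As $L\to\infty$ this
tends to $\int\Phi_\infty(qf')\,d\mu$, which is zero because $f'$ is
finite-to-one and $\mu$ is non-atomic.

It follows that the averages of the images of $\mu$ under $g^nf$ converge
to Lebesgue measure. They are supported on $X$, so $X=\T$. This
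contradiction completes the proof of Theorem \ref{thm:main}.

\subsubsection*{Remarks}

Furstenberg's theorem is an input to the proof, through Lemma
\ref{lem:affine}. Counting jets cannot replace it, because commuting maps
generate only polynomially many maps of a given word length.

Proposition \ref{prop:few} does not use analyticity, and applies to every
non-trivial invariant set of a $C^2$ expanding map. Analyticity enters
afterwards, mainly to turn a coincidence between two words near one point
into a global identity.

\section{Problems}

Our theorem leaves one case open. The argument in positive dimension that
allows critical points relies on the linearity of $g$.

\begin{problem}
Does Theorem \ref{thm:main} hold when $g$ is not analytically conjugate to
$T_a$ and $f$ has critical points?
\end{problem}

We used repeatedly that $f$ is analytic on the whole circle. Maps of the
interval admit further exceptions. For instance,
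$\{0\}\cup\{2^{-n}:n\geq1\}$ is invariant under $T_2$ and $x\mapsto x^2$.

\begin{problem}
Let $f:[0,1]\to[0,1]$ be analytic and not affine. Is every proper closed
subset of $[0,1]$ that is invariant under $T_a$ and $f$ countable?
\end{problem}

Lastly, a measure of zero entropy may have full support, so our results
say nothing about the following.

\begin{problem}
Let $f,g$ be analytic expanding maps that do not become affine under a
common topological conjugacy. Must a non-atomic probability measure
invariant under both be absolutely continuous?
\end{problem}

\end{document}
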